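\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}

\title{On Einstein $4$-manifolds with definite intersection form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we construct closed Einstein $4$-manifolds homeomorphic to $\CP\#\CP\#\CP$, the largest simply-connected definite $4$-manifold allowed by the Hitchin-Thorpe inequality. The construction rests on a Dehn filling theorem for complex hyperbolic surfaces, in which each cusp is closed by one Taub-NUT bubble. As a further application, we obtain an Einstein manifold homeomorphic to $(4q+3)\CP\#q\CPb$ for every $q\ge0$.
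\end{abstract}

\tableofcontents

\section{Introduction}

A basic problem in four-dimensional geometry is to decide which closed manifolds admit an Einstein metric, see \cite{Be87,An08,Le26}. A closed oriented Einstein $4$-manifold $Y$ satisfies the Hitchin-Thorpe inequality \cite{Hit74,Th69}
\begin{align}\label{eq:HT}
2\chi(Y)\ge 3|\tau(Y)|,
\end{align}
and equality forces $Y$ to be flat or covered by a $K3$ surface.

This inequality is most restrictive when the intersection form is definite. By the theorems of Donaldson \cite{Do83} and Freedman \cite{Fr82}, a simply-connected smooth $Y$ with definite form is homeomorphic to the connected sum $k\CP$ of $k$ projective planes. If $Y$ is Einstein, then \eqref{eq:HT} and its equality case give $k\le3$. The round and Fubini-Study metrics realize $k=0$ and $k=1$. To our knowledge, no example with $k\ge2$ was known, for any smooth structure or any sign of the Einstein constant. Such an example cannot be K\"ahler, and by Gursky and LeBrun \cite{GL99} it cannot have nonnegative sectional curvature. The real hyperbolic Dehn fillings \cite{An06,Ba12} and the branched covers in \cite{FP20} are aspherical. The simply-connected examples found recently by Ozuch \cite{Oz26} and by Chu and Stern \cite{CS26} have indefinite forms.

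Our first result is that the extreme value $k=3$ occurs.

\begin{thm}\label{T:001}
There exists a sequence of closed Riemannian $4$-manifolds $(Y_i,g_i)$ with $\Ric(g_i)=-6g_i$ such that each $Y_i$ is homeomorphic to $\CP\#\CP\#\CP$. The volumes converge to $\pi^2/6$ and the diameters tend to infinity.
\end{thm}

These manifolds have $2\chi-3|\tau|=1$. They are given by explicit surgeries, but we do not determine their diffeomorphism type. Thus, either the standard $3\CP$ carries infinitely many non-homothetic Einstein metrics, or there is an exotic $3\CP$ which is Einstein.

The starting point is the noncompact version of \eqref{eq:HT}. Chen and Li \cite{CL21} proved it for asymptotically flat Ricci-flat $4$-manifolds with controlled holonomy, and used the equality case to characterize the Taub-NUT metric on $\R^4$. Their assumptions at infinity have since been removed, see \cite{LS24,LZ26}. Since Taub-NUT space realizes equality, inserting it with the right orientation should raise $\chi$ by one and leave $2\chi-3|\tau|$ unchanged. However, it can only be inserted in a collapsed circle bundle, and it changes the Euler number of that bundle by one. Cusps of complex hyperbolic surfaces provide exactly this setting.

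Let $(X,g_X)$ be a noncompact complex hyperbolic surface of finite volume, normalized by $\Ric=-6g_X$. We assume that $X$ has a smooth toroidal compactification $\bar X=X\cup D_1\cup\dots\cup D_n$, so the $D_j$ are disjoint elliptic curves, and we impose the following condition.

\textbf{Symmetric cusps of degree one}: There exists a holomorphic involution $\iota$ of $\bar X$ such that for every $j$,
\begin{align}\label{SC}
D_j\cdot D_j=-1,\qquad \iota(D_j)=D_j,\qquad \iota_*=-1\ \text{ on }H_1(D_j,\Z).\tag{SC}
\end{align}

Let $F$ be the compact $4$-manifold with a circle action which is free away from one fixed point and whose orbit space is a solid torus. It is known as the fishtail neighborhood, and $\partial F$ is a circle bundle of degree one over a torus. Given primitive classes $\sigma_j\in H_1(D_j,\Z)$, we truncate each cusp of $X$ and attach a copy of $F$, matching the circle fibers and sending the meridian of the solid torus to $\sigma_j$ (see Section \ref{sub:approx}). We denote the resulting closed manifold by $Y(\sigma)$, and the length of $\sigma_j$ in a fixed flat metric on $D_j$ by $|\sigma_j|$. The main theorem is the following.

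\begin{thm}\label{T:002}
Suppose $X$ satisfies \eqref{SC} and fix $A\ge1$. If $\min_j|\sigma_j|$ is sufficiently large and $\max_j|\sigma_j|\le A\min_j|\sigma_j|$, then $Y(\sigma)$ admits a metric $g_\sigma$ with $\Ric(g_\sigma)=-6g_\sigma$. As $\min_j|\sigma_j|\to\infty$, the following properties hold.
\begin{enumerate}[label=(\roman*)]
\item $g_\sigma$ converges to $g_X$ in $C^2$ on compact subsets of $X$, and its volume converges to that of $X$.
\item After rescaling at the fixed point of any copy of $F$, $g_\sigma$ converges to the Taub-NUT metric.
\end{enumerate}
\end{thm}

Theorem \ref{T:002} is a complex hyperbolic counterpart of Anderson's Dehn filling \cite{An06}. It differs from the K\"ahler-Einstein cusp closing of Fu, Hein and Jiang \cite{FHJ25}, in that our bubbles are hyperk\"ahler for the orientation opposite to the complex one, and our fillings kill the classes $\sigma_j$ at will. We apply it to a surface of Hirzebruch \cite{Hir84} with $\chi=1$ and four cusps. This gives Theorem \ref{T:001} and also the next result.

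\begin{thm}\label{T:003}
For every $q\ge0$, there exists a closed Einstein $4$-manifold with negative scalar curvature which is homeomorphic to $(4q+3)\CP\#q\CPb$.
\end{thm}

For even $q$, these homeomorphism types contain no K\"ahler-Einstein surface. Indeed, $b_+$ is even for one orientation and the Miyaoka-Yau inequality fails for the other.

We now outline the proof of Theorem \ref{T:002}. The approximate metric has three parts: the thick part of $X$, a neck with Heisenberg symmetry, and a core. The neck is found by a shooting argument. The core is the Ooguri-Vafa metric \cite{OV96}, used in gluing by Gross and Wilson \cite{GW00}, divided by a screw motion of small step $L\sim|\sigma|^{-2}$. Its base is the flat $3$-manifold of Gromov discussed in \cite[Section $2.1$]{CL21}. The screw motion is what makes room for a long circle inside a cusp of fixed shape.

For the linear theory, we use the principle of Biquard and Rollin \cite{BR09} and of Fine, Krasnov and Singer \cite{FKS21} that an Einstein metric is rigid if one block $R^+$ of its curvature is negative. This holds on $X$ and on the neck. On the core, however, $R^+=0$, and displacing the bubble produces eigenvalues which are very small compared with the curvature. We deal with this in three steps. First, we add a term to the equation which suppresses all modes without the local symmetries of the core, and solve the modified equation. Secondly, we show that the added term is smaller than any prescribed power of $L$ (Proposition \ref{P:almost}). Thirdly, this accuracy lets us compute $R^+$ on the core by the maximum principle (Lemma \ref{L:Rplus}). The result is a spectral gap (Proposition \ref{P:gap}), which removes the remaining error.

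\medskip
{\bf Organization of the paper}: Section $2$ describes the model metrics. Section $3$ contains a Weitzenb\"ock formula and the key estimate on the core. In Section $4$, we build the approximate metric and invert the modified linear operator. Theorem \ref{T:002} is proved in Section $5$, and Theorems \ref{T:001} and \ref{T:003} in Section $6$. Section $7$ lists some open questions. The neck is constructed in the appendix.

\section{Examples}

On an oriented Riemannian $4$-manifold, we write $R^+=W^++\mathrm{Scal}/12$ for the block of the curvature operator acting on $\Lambda^+$. It is the identity on the unit sphere.

\subsection{Complex hyperbolic cusps}

Until Section $6$, we give $X$ the orientation \emph{opposite} to the complex one. Then $W^+=0$ and $R^+=-2$. The cusp at $D=D_j$ is $(-\infty,0]\times N$ with the metric
\begin{align}\label{eq:cusp}
dt^2+e^{2t}g_D+e^{4t}\vartheta^2.
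\end{align}
Here $g_D$ is flat, $N\to D$ is the unit normal bundle, and $\vartheta$ is a connection form whose differential is twice the area form. We use $g_D$ to define $|\sigma_j|$. The involution $\iota$ is a holomorphic isometry of $X$, so it preserves $t$ and $\vartheta$.

\subsection{The neck}

Let $\theta_0$ be a connection form over the $(\varphi,z)$-plane with $d\theta_0=dz\wedge d\varphi$. We consider the metrics
\begin{align}\label{eq:neck}
g_N=dt^2+a(t)^2d\varphi^2+b(t)^2dz^2+c(t)^2\theta_0^2,
\end{align}
with the oriented coframe $(e^0,e^1,e^2,e^3)=(dt,a\,d\varphi,b\,dz,c\,\theta_0)$. For $(i,j,k)$ cyclic, the forms $\Sigma_i=e^0\wedge e^i+e^j\wedge e^k$ are a basis of $\Lambda^+$. The following is proved in Appendix \ref{app}.

\begin{prop}\label{P:neck}
There exists a metric \eqref{eq:neck}, defined for $t\in(0,\infty)$, with $\Ric=-6g_N$ and the following properties.
\begin{enumerate}[label=(\roman*)]
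\item The function $\rho=a/b$ is increasing and tends to $0$ as $t\to0$. For some $\rho_0>0$, the four coefficients of $g_N$ agree with those of
\begin{align*}
U_0(d\rho^2+\rho^2d\varphi^2+dz^2)+U_0^{-1}\theta_0^2,\qquad U_0=\log(\rho_0/\rho),
\end{align*}
up to factors $1+O(\rho^2|\log\rho|)$ as $\rho\to0$. The errors keep this order under powers of $\rho\partial_\rho$.
\item As $t\to\infty$, the functions $e^{-t}a$, $e^{-t}b$, $e^{-2t}c$ converge to positive constants $a_\infty$, $b_\infty$ and $c_\infty=2a_\infty b_\infty$. The errors and all their derivatives are $O(e^{-4t})$.
\item $R^+\Sigma_i=-\mu_i\Sigma_i$, where $\mu_i\ge C^{-1}\rho^2$. Moreover, $(\mu_1,\mu_2,\mu_3)=(0,3,3)+O(\rho^2|\log\rho|)$ as $\rho\to0$, and $\mu_i\to2$ as $t\to\infty$.
\end{enumerate}
\end{prop}

We fix $\rho_*>0$ so small that $4\rho_*$ is a value of $\rho$ and $U_0(4\rho_*)\ge2$.

\subsection{Ooguri-Vafa metrics}\label{sub:OV}

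Let $L>0$ be small and $\varphi_0\in\R$. Throughout the paper, constants $C$ are independent of $L$ and $\varphi_0$, and
\begin{align*}
A_1\lesssim A_2\quad\text{means}\quad A_1\le|\log L|^CA_2\ \text{ for all small }L.
\end{align*}
Such factors are absorbed by any positive power of $L$.

Let $(\rho,\varphi,z)$ be cylindrical coordinates on $\R^3$, with $x+iy=\rho e^{i\varphi}$. We define the flat solid torus $(\Omega,g_E)$ as the quotient of $\{\rho\le4\rho_*\}$ by $(\varphi,z)\mapsto(\varphi+\varphi_0,z+L)$. Let $o\in\Omega$ be the image of the origin, and set
\begin{align*}
r=d(o,\cdot),\qquad w=(\rho^2+L^2)^{1/2}\ge r.
\end{align*}
The Ooguri-Vafa potential \cite{OV96}, \cite[Section $3$]{GW00} is
\begin{align*}
U=U_0+2\sum_{k\ge1}K_0(2\pi k\rho/L)\cos(2\pi kz/L),
\end{align*}
where $K_0$ is the modified Bessel function. It extends to a harmonic function on $\Omega\setminus\{o\}$, and $U-L/(2r)$ is smooth at $o$. Since $U-\log(\rho_0/L)$ is a fixed function of $(\rho/L,z/L)$, we have
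\begin{align}\label{eq:U}
1\le U\lesssim1+\frac Lr,\qquad|\partial^jU|\le C_jr^{-j}U,\qquad C^{-1}\le\frac{U}{|\log L|+L/r}\le C\ \text{ if }r\le L.
\end{align}

Take a circle bundle over $\Omega\setminus\{o\}$ with a connection form $\theta$ of period $2\pi L$ such that $d\theta=*dU$. Adding one point over $o$, we obtain the manifold $F$ with the smooth Gibbons-Hawking metric \cite{GH78}
\begin{align*}
g_F=Ug_E+U^{-1}\theta^2.
\end{align*}
It is Ricci-flat, and $\Lambda^+$ is spanned locally by the parallel forms $\omega_z=dz\wedge\theta+U*dz$ and its analogues $\omega_x,\omega_y$. The form $\omega_z$ is globally defined. We denote the vertical field with $\theta(K)=1$ by $K$. Based at the fixed point, $L^{-2}|\log L|g_F$ converges smoothly to the Taub-NUT metric.

On $\{\rho\ge L^{1/2}\}$ we have $\theta=\theta_0+\beta\,d\varphi$, where $d\theta_0=dz\wedge d\varphi$ and $\beta=-\int_\rho^\infty\rho'\,\partial_zU\,d\rho'$. There, $\beta$, $U-U_0$ and their derivatives are smaller than every power of $L$. Radial parallel transport for $\theta_0$ identifies this region with the product of an interval and $\partial F$. Hence $g_N$ is defined on it.

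We need two kinds of symmetry. The first is the half-turn $(\rho,\varphi,z)\mapsto(\rho,-\varphi,-z)$. It changes $\theta$ by a flat connection, and it inverts flat connections. So after twisting $\theta$ by a flat connection, we may assume that it lifts to an involution $\iota$ of $F$ preserving $\theta$. There are two such lifts, which differ by half a period of $K$. Notice that $\iota^*\omega_z=-\omega_z$.

The second is rotation about the axis. It lifts to the universal cover of $F$, where it commutes with the deck transformations up to the flow of $K$. Therefore, it defines a circle action on the $K$-invariant tensors of $F$. For any tensor $h$, we define $\bar h$ by averaging first along $K$ and then over this action, and we set $h^\perp=h-\bar h$. We call $h$ \emph{invariant} if $h=\bar h$. For an invariant metric, the map $h\mapsto\bar h$ is an orthogonal projection in $L^2$. It commutes with $\na$, with $\iota^*$ and with multiplication by functions of $\rho$.

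\section{Preliminary results}

We write $\|\cdot\|$ for the $L^2$ norm.

\subsection{The Einstein equation and a Weitzenb\"ock formula}

Set $E(g)=\Ric(g)+6g$ and $B_gh=\delta_gh+\frac12d\operatorname{tr}_gh$. In the Bianchi gauge \cite{Bi00}, we consider
\begin{align*}
\Phi_g(h)=2E(g+h)+2\delta^*_{g+h}B_gh=2E(g)+P_gh+Q_g(h).
\end{align*}
Here $P_g=\Delta_L+12$, with $\Delta_L$ the Lichnerowicz Laplacian. The remainder $Q_g(h)$ is a sum of terms $Rm*h*h$, $\na h*\na h$ and $h*\na^2h$, whose coefficients depend smoothly on $h$.

We write $h=fg+h^\circ$ with $h^\circ$ trace-free. Through the standard isometry $S^2_0\cong\Lambda^+\otimes\Lambda^-$, we regard $h^\circ$ as an anti-self-dual form with values in $\Lambda^+$. Define
\begin{align*}
\cD_gh=\big(\sqrt2\,d^\na h^\circ,\na(fg)\big),\qquad\cV_g(h)=-2\la R^+h^\circ,h^\circ\ra+12|fg|^2.
\end{align*}
The next lemma is essentially known, see \cite{BR09,FKS21}.

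\begin{lem}\label{L:weitz}
For any metric $g$ and any compactly supported $h$,
\begin{align}
\int\la P_gh,h\ra&\ge\|\cD_gh\|^2+\int\cV_g(h)-C\int|E(g)||h|^2,\label{eq:W1}\\
\|\na h\|^2&\le\|\cD_gh\|^2+C\int|Rm||h|^2.\label{eq:W2}
\end{align}
\end{lem}

\begin{proof}
Only the anti-self-dual part of the curvature of $\Lambda^+$ enters the Weitzenb\"ock formula on $\Lambda^+\otimes\Lambda^-$, and this part is the trace-free Ricci tensor. Hence, up to an error $O(\int|E||h|^2)$,
\begin{align*}
2\|d^\na h^\circ\|^2=\|\na h^\circ\|^2+\int\la(\mathrm{Scal}/3-2W^-)h^\circ,h^\circ\ra.
\end{align*}
The error is also $O(\int|Rm||h|^2)$, which gives \eqref{eq:W2}. Up to $O(|E|)$, we have $P_g=\na^*\na-2\mathring R$, $\mathring Rg=-6g$ and $\mathring Rh^\circ=(W^++W^--\mathrm{Scal}/12)h^\circ$. The terms with $W^-$ cancel, and \eqref{eq:W1} follows.
\end{proof}

\subsection{Estimates on the core}

\begin{lem}[Hardy's inequality]\label{L:hardy}
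For functions $u$ on $(F,g_F)$ and on $(\Omega,g_E)$ respectively,
\begin{align*}
\int_F\frac{u^2}{w^2}\lesssim\int_F|\na u|^2+\int_{\partial F}u^2,\qquad\int_\Omega\frac{u^2}{r^2}\lesssim\int_\Omega|\na u|^2+\int_{\partial\Omega}u^2.
\end{align*}
\end{lem}

\begin{proof}
Along a segment on which $\varphi$ and $z$ are constant, or along its horizontal lift,
\begin{align*}
u(\rho)^2\le2u(4\rho_*)^2+2\log(4\rho_*/\rho)\int_0^{4\rho_*}u'(s)^2s\,ds.
\end{align*}
We integrate this against $Uw^{-2}\rho\,d\rho$, using $U\lesssim1+L/\rho$, and then over all segments. This proves the first inequality, and the second with $w$ in place of $r$. These weights are comparable outside $\{r<L/4\}$, and on this ball we apply the Euclidean Hardy inequality.
\end{proof}

A $K$-invariant anti-self-dual form can be written as $\psi=\alpha\wedge\theta-U*\alpha$ for a $1$-form $\alpha$ on $\Omega\setminus\{o\}$. We say that an anti-self-dual form is \emph{odd} if the $1$-form $\alpha$ of its $K$-average changes sign under some half-turn of $\Omega$ which fixes $o$. This excludes the harmonic form $d(\theta/U)$, which is responsible for the small eigenvalues.

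\begin{prop}\label{P:asd}
If $\psi$ is an odd anti-self-dual form compactly supported in the interior of $F$, then
\begin{align*}
\|\psi/w\|\lesssim\|d\psi\|.
\end{align*}
\end{prop}

\begin{proof}
The Fourier modes along $K$ are orthogonal on both sides, so we treat them separately. Suppose $\mathcal L_K\psi=ikL^{-1}\psi$ with $k\ne0$. Since $|K|\le1$, Cartan's formula and Stokes' theorem give
\begin{align*}
L^{-1}\|\psi\|^2\le\Big|\int\mathcal L_K\psi\wedge\bar\psi\Big|\le2\|\psi\|\|d\psi\|,
\end{align*}
where the bar is complex conjugation. This suffices because $w\ge L$.

Now let $\psi$ be $K$-invariant. From here on, all norms are taken on $(\Omega,g_E)$. We have
\begin{align*}
d\psi=d\alpha\wedge\theta-UG\,dV_E,\qquad G=\dv\alpha+2\la\alpha,d\log U\ra.
\end{align*}
So we need to prove $\|U^{1/2}\alpha/w\|\lesssim I$, where $I^2=\|d\alpha\|^2+\|G\|^2$. Since $\psi$ is smooth, $\alpha$ is bounded and $\na\alpha=O(1/r)$ near $o$. In particular, $\alpha\in H^1(\Omega)$.

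\textbf{Step 1.} Solve $\Delta f=\dv\alpha$ with $f=0$ on $\partial\Omega$, and set $\gamma=\alpha-df$. For any $1$-form $\gamma$ which is normal along $\partial\Omega$, the Bochner formula reads
\begin{align}\label{eq:reilly}
\|\na\gamma\|^2+\frac1{4\rho_*}\int_{\partial\Omega}|\gamma|^2=\|d\gamma\|^2+\|\dv\gamma\|^2.
\end{align}
Thus Lemma \ref{L:hardy} and \eqref{eq:U} give $\|U^{1/2}\gamma/w\|\lesssim\|\gamma/r\|\lesssim I$. The function $f\in H^2(\Omega)$ is odd, and away from $o$ it satisfies
\begin{align*}
\dv(U^2\na f)=U^2G_1,\qquad G_1=G-2\la\gamma,d\log U\ra,\qquad\|G_1\|\lesssim I.
\end{align*}
It remains to show $\|U\na f/w\|\lesssim I$.

\textbf{Step 2.} Let $B=\{r<L/4\}$, and solve $\Delta v=UG_1\mathbf 1_{\Omega\setminus B}$ with $v=0$ on $\partial\Omega$. Since $U\lesssim1$ outside $B$, \eqref{eq:reilly} for $dv$ and Lemma \ref{L:hardy} imply $\|\na v/r\|\lesssim I$.

The function $v$ is odd, so it has mean zero on each sphere about $o$ in $B$ and on each set $\{\rho\le s\}$. The first fact gives $\|v/r\|_{L^2(B)}\le C\|\na v\|_{L^2(B)}\lesssim LI$. For $s\ge L$, the set $\{\rho\le s\}$ has a convex fundamental domain of diameter at most $3s$. Hence the Poincar\'e inequality gives $\int_{\rho\le s}v^2\lesssim s^4I^2$. Summing over $O(|\log L|)$ dyadic values of $s$, we obtain $\|v/(rw)\|\lesssim I$.

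Set $f_1=v/U$. Then $U\na f_1=\na v-v\na\log U$, and therefore $\|U\na f_1/w\|\lesssim I$.

\textbf{Step 3.} Since $U$ is harmonic, the odd function $f_2=f-f_1$ satisfies $\dv(U^2\na f_2)=U^2G_1\mathbf 1_B$ away from $o$. It vanishes on $\partial\Omega$, and $U\na f_2\in L^2$. On $B$, the function $U$ is uniformly comparable to a function of $r$. So the Poincar\'e inequality on spheres gives
\begin{align*}
\|Uf_2/r\|_{L^2(B)}\le C\|U\na f_2\|.
\end{align*}
This also justifies cutting off at $o$ when we test the equation with $f_2$. We obtain
\begin{align*}
\|U\na f_2\|^2\le\sup_B(rU)\,\|G_1\|\,\|Uf_2/r\|_{L^2(B)}\lesssim LI\|U\na f_2\|.
\end{align*}
Since $w\ge L$, we conclude that $\|U\na f_2/w\|\lesssim I$.
\end{proof}

\begin{lem}\label{L:inv}
Let $h$ be an invariant symmetric $2$-tensor compactly supported in the interior of $F$, with $\iota^*h=h$. Then $\|h/w\|\lesssim\|\cD_{g_F}h\|$.
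\end{lem}

\begin{proof}
Lemma \ref{L:hardy} controls the trace. On the universal cover, write $h^\circ=\omega_x\otimes\psi_x+\omega_y\otimes\psi_y+\omega_z\otimes\psi_z$. The components of $d^\na h^\circ$ are $d\psi_x$, $d\psi_y$ and $d\psi_z$. The form $\psi_z$ descends to $F$ and changes sign under $\iota$, so Proposition \ref{P:asd} applies to it.

Since $h$ is invariant under rotations, it is also invariant under the translation $z\mapsto z+L$. Hence $\psi_x$ and $\psi_y$ descend to the core with $\varphi_0=0$, and the integrals are unchanged. They change sign under the half-turn about the axis, so Proposition \ref{P:asd} applies to them too.
\end{proof}

\section{Analysis of the approximate metric}

\subsection{Construction of the approximate metric}\label{sub:approx}

Fix a cusp with torus $D$ and class $\sigma$. We choose Euclidean coordinates $(u_1,u_2)$ for $g_D$ such that $d\vartheta=2\,du_2\wedge du_1$ and the lattice is generated by $\sigma=(|\sigma|,0)$ and $(u_0,\operatorname{Area}(D)/|\sigma|)$. Define $T$, $L$ and $\varphi_0$ by
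\begin{align*}
2\pi a_\infty e^T=|\sigma|,\qquad b_\infty e^TL=\operatorname{Area}(D)/|\sigma|,\qquad a_\infty e^T\varphi_0=u_0.
\end{align*}
Thus $L$ is a fixed multiple of $e^{-2T}$ and of $|\sigma|^{-2}$. The substitution $u_1=a_\infty e^T\varphi$, $u_2=b_\infty e^Tz$ identifies $D$ with $\partial\Omega$. It turns $c_\infty^{-1}e^{-2T}\vartheta$ into a connection with curvature $dz\wedge d\varphi$, whose period is $2\pi L$ by \eqref{SC}.

In degree one, the translations of the torus act simply transitively on the isomorphism classes of connections with this curvature. So after a translation we can identify this connection with $\theta_0$. For the same reason, the involutions of the cusp and of $F$ then cover the same map of the torus. They coincide for one of the two lifts in Section \ref{sub:OV}. After shifting $t$ by $T$, the cusp metric \eqref{eq:cusp} becomes
\begin{align*}
dt^2+e^{2t}(a_\infty^2d\varphi^2+b_\infty^2dz^2)+c_\infty^2e^{4t}\theta_0^2,\qquad t\le T.
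\end{align*}
By Proposition \ref{P:neck} (ii), it differs from $g_N$ by $O(L^2)$ on $\{T-1\le t\le T\}$. The orientations agree, since $R^+(g_N)\to-2$.

These identifications define $Y=Y(\sigma)$ together with an involution $\iota$. We let $g_0$ be $g_F$ on $\{\rho\le L^{1/2}\}$, $g_N$ on $\{\rho\ge2L^{1/2},\ t\le T-1\}$, and $g_X$ on the truncated surface. In between, we interpolate by cutoff functions of $\rho/L^{1/2}$ and of $t-T$. The metric $g_0$ is preserved by $\iota$ and is invariant on $F=\{\rho\le4\rho_*\}$. By Proposition \ref{P:neck} (i),
\begin{align}\label{eq:g0gF}
w^j|\na^j(g_0-g_F)|\lesssim w^2\quad\text{on }F,\qquad j\ge0.
\end{align}

The values of $L$ at different cusps have bounded ratios, so we use one letter for all of them. Sets such as $\{\rho\le s\}$ refer to all cores together, and $\{\rho\ge s\}$ denotes the rest of $Y$. We extend $w$ smoothly and positively along the necks, so that it equals $1$ beyond a fixed value of $t$.

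\subsection{Weighted estimates}

From \eqref{eq:U}, the Taub-NUT limit at the fixed point and Proposition \ref{P:neck}, we have
\begin{align}\label{eq:geom}
w^{j+2}|\na^jRm(g_0)|+w^{j-1}|\na^jw|\lesssim1,\qquad j\ge0.
\end{align}
Moreover, for any fixed $C_1$, a ball of radius $|\log L|^{-C_1}w$ has volume $\gtrsim L^2w^2$. Indeed, on the core the fiber and the period in $z$ each contribute a factor $L$, while on the neck the level sets of $t$ have bounded diameter and volume comparable to $L^2e^{4t}$. We define
\begin{align*}
\|h\|_k=\sum_{j\le k}\|w^{j-1}\na^jh\|,\qquad|h|_k=\sum_{j\le k}\sup w^j|\na^jh|.
\end{align*}

\begin{lem}\label{L:norms}
For each fixed $k$, the following estimates hold.
\begin{enumerate}[label=(\roman*)]
\item $|h|_k\lesssim L^{-1}\|h\|_{k+3}$ and $\|h\|_{k+1}^2\lesssim\|h\|_k\|h\|_{k+2}$.
\item $\|h\|_{k+2}\lesssim\|w^2P_{g_0}h\|_k+\|h\|_0$.
\item If $k\ge10$ and $\|h\|_k,\|h'\|_k\le L^{3/2}$, then
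\begin{align*}
\|w^2(Q_{g_0}(h)-Q_{g_0}(h'))\|_{k-2}\lesssim L^{-1}(\|h\|_k+\|h'\|_k)\|h-h'\|_k.
\end{align*}
\item $\|w^2E(g_0)\|_k\lesssim L^2$.
\end{enumerate}
In (ii) and (iii), $g_0$ may be replaced by any $g$ with $|g-g_0|_{k+4}\le L^{1/2}$.
\end{lem}

\begin{proof}
On a ball of radius $|\log L|^{-C_1}w$ with $C_1$ large, the curvature is bounded after rescaling. The Sobolev inequality with volume-averaged norms then holds with a uniform constant, as one sees by lifting through the exponential map. Together with the volume bound, this gives the first part of (i). The second part and (ii) follow by integrating by parts and commuting derivatives, using \eqref{eq:geom}. In each term of (iii), all factors but one carry at most $k/2$ derivatives, and we bound these by (i).

For (iv), notice that $E(g_0)$ is supported in two regions. The set $\{\rho\le2L^{1/2}\}$ has volume $\lesssim L^3$, and there $w\lesssim L^{1/2}$ and $w^j|\na^jE|\lesssim1$ by \eqref{eq:g0gF}. The set $\{T-1\le t\le T\}$ has bounded volume, and there $E=O(L^2)$ with all derivatives.
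\end{proof}

\subsection{The modified linear operator}

Let $\kappa(\rho)$ be a cutoff function which equals $1$ for $\rho\le2\rho_*$ and $0$ for $\rho\ge3\rho_*$. By \eqref{eq:geom}, we can choose $1\le\Lambda\lesssim1$ such that the zeroth order part of $P_{g_0}$ is bounded by $\frac12\Lambda w^{-2}$. Define
\begin{align*}
\cP h=P_{g_0}h+\Lambda w^{-2}\kappa^2h^\perp.
\end{align*}
From now on, all symmetric $2$-tensors on $Y$ are assumed to be preserved by $\iota$.

\begin{prop}\label{P:linear}
For small $L$, the operator $\cP$ is invertible, and $\|h\|_k\lesssim L^{-1/25}\|w^2\cP h\|_{k-2}$ for each fixed $k\ge2$.
\end{prop}

\begin{proof}
Write $\cD=\cD_{g_0}$ and set
\begin{align*}
S=\|\cD h\|^2+\|wh\|^2+\|\kappa h^\perp/w\|^2.
\end{align*}
On $\{\rho\ge2L^{1/2}\}$, Proposition \ref{P:neck} (iii) gives $\cV_{g_0}(h)-C|E||h|^2\ge C^{-1}w^2|h|^2$. On the complement, $|R^+|+|E|\lesssim1\lesssim Lw^{-2}$. Hence \eqref{eq:W1} implies
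\begin{align}\label{eq:lin1}
S\lesssim\Big|\int\la\cP h,h\ra\Big|+L\|h/w\|^2.
\end{align}

Let $\delta=L^{1/100}$, and let $\eta(\rho)$ be a cutoff function which equals $1$ for $\rho\le\delta$ and $0$ for $\rho\ge2\delta$. Clearly,
\begin{align*}
\int_{\rho\ge\delta}\frac{|h|^2}{w^2}+\|\eta h^\perp/w\|^2\lesssim\delta^{-4}S.
\end{align*}
For $h_1=\eta\bar h$, we use Lemma \ref{L:inv}, \eqref{eq:g0gF} and \eqref{eq:W2} in turn to get
\begin{align*}
\|h_1/w\|\lesssim\|\cD h_1\|+\delta^2(\|\na h_1\|+\|h_1/w\|)\lesssim\|\cD h_1\|+\delta^2\|h_1/w\|.
\end{align*}
The last term can be absorbed. Moreover, $\|\cD h_1\|\le\|\cD(\eta h)\|\lesssim\delta^{-2}S^{1/2}$. Therefore $\|h/w\|^2\lesssim\delta^{-4}S$.

Combining this with \eqref{eq:lin1}, we obtain $\|h\|_0\lesssim\delta^{-4}\|w^2\cP h\|_0$. Since $\|\kappa^2h^\perp\|_j\lesssim\|h\|_j$ for all $j$, the higher estimates follow inductively from Lemma \ref{L:norms} (ii). Finally, $\cP$ is injective and Fredholm of index zero.
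\end{proof}

\section{Proof of the main theorem}

\subsection{Solution of the modified equation}

\begin{prop}\label{P:almost}
For small $L$, there exists a smooth metric $g_1$ on $Y$, preserved by $\iota$, such that
\begin{align*}
|g_1-g_0|_{30}\le L^{9/10}\quad\text{and}\quad|E(g_1)|_{20}\le L^{20}.
\end{align*}
\end{prop}

\begin{proof}
Fix a large integer $k$ divisible by $4$, and write $Q=Q_{g_0}$. By Lemma \ref{L:norms} and Proposition \ref{P:linear}, the map $h\mapsto-\cP^{-1}(2E(g_0)+Q(h))$ is a contraction of the ball $\|h\|_k\le L^{39/20}$. Its fixed point is smooth by elliptic regularity and satisfies
\begin{align}\label{eq:mod}
\Phi_{g_0}(h)=-\Lambda w^{-2}\kappa^2h^\perp,\qquad|h|_{k-3}\le L^{9/10}.
\end{align}
We set $g_1=g_0+h$.

\textbf{Step 1: $h^\perp$ is small away from the axis.} For $\rho_*\le\rho\le4\rho_*$, each level set of $\rho$ is a circle bundle with fibers of length $O(L)$. Its base is uniformly bi-Lipschitz to $(D,e^{-2T}g_D)$. Hence the first nonzero eigenvalue of the level set is at least $C^{-1}L^{-1}$. The components of $h^\perp$ in the coframe $(e^i)$ have mean zero on each level set. Applying the Laplacian of the level set $k/2$ times, we obtain
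\begin{align}\label{eq:perp1}
\|h^\perp\|_{L^2(\rho_*\le\rho\le4\rho_*)}\le CL^{k/2}.
\end{align}

\textbf{Step 2: $h^\perp$ is small near the axis.} The tensors $E(g_0)$ and $Q(\bar h)$ are invariant. So on $\{\rho\le2\rho_*\}$, equation \eqref{eq:mod} implies
\begin{align}\label{eq:perp2}
(P_{g_0}+\Lambda w^{-2})h^\perp=-(Q(h)-Q(\bar h))^\perp.
\end{align}
We can write $Q(h)-Q(\bar h)=\sum_{j=0}^2q_j*\na^jh^\perp$, where $|q_j|\lesssim L^{9/10}w^{j-2}$ and $|\na q_2|\lesssim L^{9/10}w^{-1}$.

Let $\eta(\rho)$ equal $1$ for $\rho\le\rho_*$ and $0$ for $\rho\ge2\rho_*$. We test \eqref{eq:perp2} with $\eta^2h^\perp$, so that the projection on the right can be dropped. After one integration by parts in the term with $q_2$, the right side is absorbed, up to terms containing $\na\eta$. By the choice of $\Lambda$, we get
\begin{align*}
\|\eta\na h^\perp\|+\|\eta h^\perp/w\|\lesssim\big\||\na\eta|h^\perp\big\|.
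\end{align*}
With \eqref{eq:perp1}, this gives $\|\kappa^2h^\perp\|_0\lesssim L^{k/2}$. Since $\|\kappa^2h^\perp\|_k\lesssim1$, interpolation shows that $\Phi=\Phi_{g_0}(h)$ satisfies
\begin{align}\label{eq:Phi}
\|w^2\Phi\|_{k/2}\lesssim L^{k/4}.
\end{align}

\textbf{Step 3: the gauge term is small.} Let $\xi=B_{g_0}h$, so that $2E(g_1)+2\delta_{g_1}^*\xi=\Phi$. We apply $B_{g_1}$, and use $B_{g_1}E(g_1)=0$ and $2B\delta^*=\na^*\na-\Ric$. With respect to $g_1$, this gives
\begin{align}\label{eq:gauge}
\na^*\na\xi+6\xi+(\delta^*\xi)(\xi,\cdot)-\tfrac12\Phi(\xi,\cdot)=B_{g_1}\Phi.
\end{align}
At a maximum point of $|\xi|$, we have $(\delta^*\xi)(\xi,\xi)=\frac12\la\xi,d|\xi|^2\ra=0$. Therefore $5\sup|\xi|\le\sup|B_{g_1}\Phi|\lesssim L^{k/4-4}$. Since $\|w\xi\|_{k-1}\lesssim1$, Lemma \ref{L:norms} (i) gives $|\xi|_{21}\le L^{30}$ if $k$ is large. Together with \eqref{eq:Phi}, this proves the bound for $E(g_1)$.
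\end{proof}

\subsection{The self-dual curvature on the core}

By \eqref{eq:g0gF} and Proposition \ref{P:almost},
\begin{align}\label{eq:g1gF}
w^j|\na^j(g_1-g_F)|\lesssim w^2+L^{9/10}\quad\text{on }F,\qquad j\le30.
\end{align}
This alone only gives $|R^+(g_1)|\lesssim1+L^{9/10}w^{-2}$, which is large near the bubble. The Einstein equation improves it. Let $R_0$ be the $g_F$-parallel $4$-tensor on $F$ which acts by $-3$ on $\omega_x,\omega_y$ and by $0$ on $\omega_z$ and $\Lambda^-$.

\begin{lem}\label{L:Rplus}
We have $|R^+(g_1)-R_0|\lesssim w^2+L^{2/5}$ on $F$. Moreover, there exists $0<\epsilon\lesssim L^{2/5}$ such that $R^+(g_1)\le\epsilon-C^{-1}w^2$ on $Y$.
\end{lem}

\begin{proof}
Let $\delta=L^{1/5}$. On $\{\rho\ge\delta\}$ we have $|R^+(g_1)-R^+(g_0)|\lesssim L^{9/10}\delta^{-2}=L^{1/2}$. There, both claims follow from Proposition \ref{P:neck} (iii), because $|\Sigma_1-\omega_z|\lesssim w^2$. It remains to prove that $Z=R^+(g_1)-R_0$ satisfies $|Z|\lesssim\delta^2$ on $\{\rho\le\delta\}$. We already know this on the boundary.

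We work with the metric $g_1$. The Bochner formula for $W^+$ \cite[16.73]{Be87}, with the Ricci terms retained, has the form
\begin{align*}
\na^*\na R^+=R^+*R^++\na^2E+Rm*E,
\end{align*}
where $\na^2E$ stands for contractions of this tensor. The large curvature $W^-$ occurs only in the last term, which is negligible. By \eqref{eq:g1gF}, both $|R^+|$ and $|\na^2R_0|$ are $\lesssim\delta^2w^{-2}$ on $\{\rho\le\delta\}$. If $m_0$ is the maximum of $|Z|$ on this set, then in the weak sense
\begin{align}\label{eq:Z}
-\Delta|Z|\lesssim\delta^2(1+m_0)w^{-2}.
\end{align}

Let $v\ge0$ solve $\Delta v=-w^{-2}$ on $\{\rho\le2\delta\}$ with zero boundary values. Testing with $v$ and using Lemma \ref{L:hardy}, we get $\|v/w\|\lesssim\|w^{-1}\|_{L^2(F)}\lesssim L$. The interior versions of Lemma \ref{L:norms} (i) and (ii) then give $v\lesssim1$ on $\{\rho\le\delta\}$. Using $v$ as a barrier in \eqref{eq:Z}, we conclude that $m_0\lesssim\delta^2+\delta^2(1+m_0)$. Hence $m_0\lesssim\delta^2$.
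\end{proof}

The kernel of $R_0$ is consistent with Biquard's obstruction \cite{Bi13}, since the universal cover of $F$ contains a chain of spheres of self-intersection $-2$.

\subsection{Perturbation to an Einstein metric}

\begin{prop}\label{P:gap}
For small $L$, we have $\int\la P_{g_1}h,h\ra\ge L^{1/2}\|h\|^2$ for all $h$ preserved by $\iota$.
\end{prop}

\begin{proof}
Write $\cD=\cD_{g_1}$ and $\cV=\cV_{g_1}$, and set
\begin{align*}
S=\|\cD h\|^2+\int\big(\cV(h)+2\epsilon|h|^2\big).
\end{align*}
By Lemma \ref{L:Rplus}, the last integrand is at least $C^{-1}w^2|h|^2$. So for $\delta=L^{1/6}$,
\begin{align}\label{eq:gap1}
\int_{\rho\ge\delta}|h|^2\lesssim\delta^{-2}S.
\end{align}

On $\{\rho\le2\delta\}$ we decompose $h=\omega_z\otimes\psi+h'$, where $h'$ is orthogonal to $\omega_z\otimes\Lambda^-$ with respect to $g_F$. By Lemma \ref{L:Rplus} and \eqref{eq:g1gF}, we have $6|h'|^2-\cV(h)\lesssim\delta^2|h|^2$ there. Hence
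\begin{align}\label{eq:gap2}
\int_{\rho\le2\delta}|h'|^2\lesssim S+\delta^2\|h\|^2.
\end{align}

It remains to estimate $\psi$, which is odd because $\iota^*\omega_z=-\omega_z$. Let $\eta(\rho)$ equal $1$ for $\rho\le\delta$ and $0$ for $\rho\ge2\delta$, and set $h_1=\eta h$. Since $w\ge L$, \eqref{eq:g1gF} implies
\begin{align*}
|\cD_{g_F}h_1|\lesssim|\cD h_1|+L^{-1/10}\big(w|\na h_1|+|h_1|\big).
\end{align*}
Applying \eqref{eq:W2} to $wh_1$, we get $\|w\na h_1\|\lesssim\delta\|\cD h_1\|+\|h_1\|$. Therefore, Proposition \ref{P:asd} and \eqref{eq:gap1} give
\begin{align}\label{eq:gap3}
\|\eta\psi\|\lesssim\delta\|\cD_{g_F}h_1\|\lesssim\delta\|\cD h_1\|+\delta L^{-1/10}\|h\|\lesssim\delta^{-1}S^{1/2}+L^{1/15}\|h\|.
\end{align}

Combining \eqref{eq:gap1}, \eqref{eq:gap2} and \eqref{eq:gap3}, we obtain $L^{1/3}\|h\|^2\lesssim S$. On the other hand, \eqref{eq:W1} gives $\int\la P_{g_1}h,h\ra\ge S-(2\epsilon+CL^{20})\|h\|^2$. Since $\epsilon\lesssim L^{2/5}$, the proposition follows.
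\end{proof}

\begin{proof}[Proof of Theorem \ref{T:002}]
Since $L\le w\le C$, Proposition \ref{P:gap} and Lemma \ref{L:norms} (ii) show that $P_{g_1}$ is invertible on tensors preserved by $\iota$, with $\|h\|_{10}\le L^{-3}\|w^2P_{g_1}h\|_8$. The volume of $Y$ is bounded, so $\|w^2E(g_1)\|_8\le L^{19}$. By Lemma \ref{L:norms} (iii), the map
\begin{align*}
h\mapsto-P_{g_1}^{-1}\big(2E(g_1)+Q_{g_1}(h)\big)
\end{align*}
is a contraction of the ball $\|h\|_{10}\le L^5$. Its fixed point is a smooth solution of $\Phi_{g_1}(h)=0$. The maximum principle used for \eqref{eq:gauge}, now with $\Phi=0$, gives $B_{g_1}h=0$. Thus $g_\sigma=g_1+h$ satisfies $\Ric(g_\sigma)=-6g_\sigma$.

Finally, $|g_\sigma-g_0|_2\le2L^{9/10}$. Properties (i) and (ii) hold for $g_0$ by construction, and hence for $g_\sigma$.
\end{proof}

\section{Einstein manifolds with definite intersection form}

\subsection{Topology of the fillings}

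In this section, $Y(\sigma)$ carries the orientation which extends the complex orientation of $X$.

\begin{lem}\label{L:top}
If $X$ satisfies \eqref{SC} and has $n$ cusps, then $\chi(Y(\sigma))=\chi(\bar X)+n$ and $\tau(Y(\sigma))=\tau(\bar X)+n$. Moreover, $\pi_1(Y(\sigma))$ is the quotient of $\pi_1(\bar X)$ by the normal closure of $\sigma_1,\dots,\sigma_n$.
\end{lem}

\begin{proof}
We pass from $\bar X$ to $Y(\sigma)$ by replacing the normal disc bundle of each $D_j$ by $F$. The disc bundle has $\chi=0$ and $\tau=-1$. Its fundamental group is the quotient of that of its boundary by the fiber.

The circle action on $F$ has one fixed point, so $\chi(F)=1$ and $\pi_1(F)=\pi_1(\Omega)=\Z$. This group is the quotient of $\pi_1(\partial F)$ by the fiber and a lift of $\sigma_j$. It follows that $b_3(F)=0$ and $b_2(F)=1$. Since $b_1(\partial F)=2$, the map $H_2(F,\partial F;\R)\to H_1(\partial F;\R)$ is nonzero and hence injective. So the intersection form of $F$ vanishes. The lemma now follows from Novikov additivity and van Kampen's theorem.
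\end{proof}

\subsection{Hirzebruch's surface}

Let $\zeta=e^{\pi i/3}$. In the abelian surface $\C^2/\Z[\zeta]^2$, consider the four elliptic curves through the origin with directions
\begin{align*}
(1,0),\qquad(0,1),\qquad(1,1),\qquad(\zeta^{-1},1).
\end{align*}
Since $\zeta$ and $1-\zeta$ are units, any two of them meet only at the origin. Let $\bar X$ be the blow-up at the origin, and $D_1,\dots,D_4$ the proper transforms. They are disjoint, and $D_j\cdot D_j=-1$. We use the following known fact.

\begin{thm}[Hirzebruch \cite{Hir84}, Holzapfel \cite{Ho86}; see also \cite{DS18}]
The complement $X=\bar X\setminus\bigcup D_j$ is a complex hyperbolic surface of finite volume, and $\bar X$ is its toroidal compactification.
\end{thm}

Multiplication by $-1$ lifts to $\bar X$, so \eqref{SC} holds. We have $\chi(\bar X)=1$, $\tau(\bar X)=-1$ and $\pi_1(\bar X)=\Z[\zeta]^2$. By the Gauss-Bonnet formula, the volume of $X$ is $\pi^2\chi(X)/6=\pi^2/6$.

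\begin{proof}[Proof of Theorems \ref{T:001} and \ref{T:003}]
Fix an integer $d\ge1$. For a large integer $i$, set $u=i+\zeta$ and
\begin{align*}
\sigma_1=(u+1,0),\qquad\sigma_2=(0,u),\qquad\sigma_3=(u,u),\qquad\sigma_4=\big(\zeta^{-1}(u+d),u+d\big).
\end{align*}
Each $\sigma_j$ is primitive in $H_1(D_j,\Z)$ and has length comparable to $i$. By Theorem \ref{T:002}, $Y_i=Y(\sigma)$ is Einstein for all large $i$.

The group $\Z[\zeta]/\Z u$ is infinite cyclic and generated by $1$. So the quotient of $\pi_1(\bar X)$ by $\sigma_2$ and $\sigma_3$ is $\Z^2$, in which $\sigma_1=(1,0)$ and $\sigma_4=(*,d)$. Lemma \ref{L:top} gives
\begin{align*}
\pi_1(Y_i)=\Z/d\Z,\qquad\chi(Y_i)=5,\qquad\tau(Y_i)=3.
\end{align*}
For $d=1$, the manifold $Y_i$ is simply-connected with a positive definite unimodular form of rank $3$. Such a form is diagonal, so $Y_i$ is homeomorphic to $3\CP$ by Freedman's theorem \cite{Fr82}. The claims on volume and diameter follow from Theorem \ref{T:002} (i). This proves Theorem \ref{T:001}.

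For $d=q+1\ge2$, the universal cover of $Y_i$ has $\chi=5d$ and $\tau=3d$. Thus $b_+=4q+3$ and $b_-=q$. By Freedman's theorem and the classification of indefinite forms, it suffices to find a sphere in $Y_i$ on which $w_2\ne0$.

The exceptional sphere in $\bar X$ has $w_2\ne0$. After an isotopy, it meets each of the four disc bundles in one fiber. We replace these four discs by circle-invariant discs in the copies of $F$, centered at the fixed points. Frame the tangent bundle along each boundary circle invariantly under the circle action. The obstruction to extending this framing over an invariant disc is the class in $\pi_1(SO(4))$ of the isotropy action at its center. It is nonzero for the weights $(1,0)$ in the disc bundle, and zero for the weights $(1,\pm1)$ in $F$. Since there are four discs, the value of $w_2$ does not change. This proves Theorem \ref{T:003}.
\end{proof}

\section{Further discussion}

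We end with three questions which are left open.

\begin{quest}
Are the manifolds $Y_i$ in Theorem \ref{T:001} diffeomorphic to the standard $3\CP$?
\end{quest}

\begin{quest}
Is there an Einstein $4$-manifold homeomorphic to $\CP\#\CP$?
\end{quest}

By Theorem \ref{T:001}, this is the only simply-connected definite homeomorphism type for which the answer is unknown. Performing our surgery on three of Hirzebruch's four curves gives the right values $\chi=4$ and $\tau=2$, but three relations cannot kill $\Z^4$.

\begin{quest}
Does Theorem \ref{T:002} have an analogue without \eqref{SC}?
\end{quest}

A cusp of degree $e$ would require $e$ bubbles along the axis of the core. Their relative positions correspond to the kernel of $R_0$, so Lemma \ref{L:Rplus} would have to be carried to the next order.

\appendix
\section{Construction of the neck}\label{app}

In this appendix, we prove Proposition \ref{P:neck}. We solve $\Ric=-6\lambda g$ with $\rho_0=1$, using $\lambda\ge0$ as a shooting parameter, and rescale at the end.

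Let $H_1,H_2,H_3$ be the logarithmic $t$-derivatives of $a,b,c$. Set $H=\sum H_i$, $V=abc$ and $m=c/(2ab)$. The level sets of $t$ have Ricci eigenvalues $(-2m^2,-2m^2,2m^2)$, so the Einstein equation for \eqref{eq:neck} is
\begin{gather}
H_i'+HH_i=6\lambda-2m^2\quad(i=1,2),\qquad H_3'+HH_3=6\lambda+2m^2,\label{A:ev}\\
H_1H_2+H_2H_3+H_3H_1+m^2-6\lambda=0.\label{A:con}
\end{gather}
Under \eqref{A:ev}, the product of $V^2$ and the left side of \eqref{A:con} is constant.

\textbf{Step 1: solutions near $\rho=0$.} Define $s$ by $dt=V\,ds$, and look for solutions with $a/b=e^s$, $bc=e^p$ and $c/b=e^q$. Then $V^2=e^{2s+3p-q}$, and \eqref{A:ev} becomes
\begin{align}\label{A:pq}
p_{ss}=12\lambda e^{2s+3p-q},\qquad q_{ss}=e^{2p+2q}.
\end{align}
For $s<0$, we put $q=-\log|s|+\tilde q$ and $\nu(s)=|s|e^{2s}$. Then
\begin{align*}
p_{ss}=12\lambda\nu e^{3p-\tilde q},\qquad\tilde q_{ss}=s^{-2}(e^{2p+2\tilde q}-1).
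\end{align*}
There is a small $\epsilon_0>0$ with the following property. If $s_1\le-\epsilon_0^{-1}$ and $\lambda\nu(s_1)\le\epsilon_0$, then integrating twice from $-\infty$ is a contraction on a ball of radius $C\lambda$ for the norm $\sup_{s\le s_1}(|p|+|\tilde q|)/\nu$. We obtain a solution, continuous in $\lambda$, such that $p$, $\tilde q$ and all their derivatives are $O(\lambda\nu)$. The constant associated with \eqref{A:con} is zero, as one sees by letting $s\to-\infty$. Since $V$ is integrable, we can normalize $t\to0$ as $s\to-\infty$. This gives (i). We extend each solution to its maximal interval.

\textbf{Step 2: the sign of $R^+$.} Let $\lambda>0$, and set $A_1=H_1+m$, $A_2=H_2+m$, $A_3=H_3-m$. Then $d\Sigma_i=(A_j+A_k)\,e^0\wedge e^j\wedge e^k$, so the connection forms of $\Lambda^+$ are $A_ie^i$. Its curvature forms are
\begin{align*}
d(A_ie^i)+A_jA_k\,e^j\wedge e^k=(A_i'+H_iA_i)\,e^0\wedge e^i+\mu_i\,e^j\wedge e^k,
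\end{align*}
where
\begin{align}\label{A:mu}
\mu_1=A_2A_3,\qquad\mu_2=A_3A_1,\qquad\mu_3=A_1A_2-2mA_3.
\end{align}
Since the metric is Einstein, these forms are self-dual. Thus $R^+\Sigma_i=-\mu_i\Sigma_i$, $\sum\mu_i=6\lambda$, and
\begin{align}\label{A:bianchi}
A_i'+H_iA_i=\mu_i,\qquad\mu_i'+(A_j+A_k)\mu_i=A_j\mu_k+A_k\mu_j.
\end{align}
The second equation follows from the first by differentiating \eqref{A:mu}.

As $s\to-\infty$, Step $1$ gives $VA_1=1+O(\nu)$, $VA_2=O(\nu)$, $VA_3=O(\nu)$, $Vm=O(1)$ and $V^2\sim\nu$. Hence $\mu_1=O(\nu)$, and $\mu_2,\mu_3$ are bounded. By \eqref{A:bianchi},
\begin{align*}
(\mu_2-\mu_3)_s=-2(\mu_2-\mu_3)+O(\nu).
\end{align*}
Integrating from $-\infty$ gives $\mu_2-\mu_3=O(\nu)$. Therefore $(\mu_1,\mu_2,\mu_3)=(0,3\lambda,3\lambda)+O(\nu)$. Now \eqref{A:mu} shows that $A_2,A_3\ge2\lambda V$ and $\mu_1\ge4\lambda^2V^2$ near $s=-\infty$. So all $A_i$ and $\mu_i$ are positive initially. As long as they are positive, the right sides in \eqref{A:bianchi} are positive, and hence none of them can reach zero.

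\textbf{Step 3: the choice of $\lambda$.} We have $2m=e^{-s+(3q-p)/2}$, so \eqref{A:pq} gives
\begin{align}\label{A:m}
(\log m)_{ss}=6V^2(m^2-\lambda).
\end{align}
Near $s=-\infty$, we have $m^2>\lambda$ and $m_s<0$. Let $I_1$ be the set of $\lambda>0$ for which $m^2<\lambda$ somewhere, and $I_2$ the set for which $m_s>0$ somewhere. Both sets are open.

They are also disjoint. Consider the first time at which one of the two initial inequalities fails. They cannot fail together, since then $m$ would be constant by uniqueness for \eqref{A:m}. If $m^2=\lambda$ and $m_s<0$ at that time, then $\log m$ is concave afterwards and $\lambda\notin I_2$. If $m_s=0$ and $m^2>\lambda$, then $\log m$ is convex afterwards and $\lambda\notin I_1$.

For $\lambda=0$ we have $2m=e^{-s}|s|^{-3/2}$, which is increasing at $s=-1$. So $I_2$ contains all small $\lambda$. For large $\lambda$, choose $s_1$ with $\lambda\nu(s_1)=\epsilon_0$, so that $s_1\to-\infty$ as $\lambda\to\infty$. By Step $1$, $m^2(s_1)\le C\lambda/(\epsilon_0s_1^2)<\lambda$. So $I_1$ contains all large $\lambda$.

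By connectedness, some $\lambda>0$ lies in neither set. We multiply its metric by $\lambda$, and rescale $z$ and $\theta_0$ by $\sqrt\lambda$. This gives a solution with $\Ric=-6g$ and $\rho_0=\sqrt\lambda$, along which $m\ge1$ and $m'\le0$.

\textbf{Step 4: convergence to the cusp.} Since $A_3>0$, we have $H_3>1$. Since $(\log m)'=H_3-H_1-H_2\le0$, we have $H\ge2H_3>2$. Moreover, \eqref{A:ev} gives $H'=18-2m^2-H^2$. So away from $t=0$, the functions $m$ and $H$ are bounded, and so are the $H_i$ by \eqref{A:ev}. Hence the solution exists for all $t>0$.

The monotone function $m$ has a limit $m_\infty\ge1$. The same equations then show that $H$ and all $H_i$ converge, and that $(\log m)'\to6(m_\infty^2-1)/\lim H$. This forces $m_\infty=1$, and therefore
\begin{align*}
(m,H_1,H_2,H_3)\longrightarrow(1,1,1,2).
\end{align*}
We linearize the system at this rest point in the variables $H_1-H_2$, $\log m$, $(\log m)'$ and $H$. The eigenvalues are $-4$, $2$, $-6$ and $-8$. By the stable manifold theorem, the convergence is $O(e^{-4t})$, together with all derivatives. Integration gives (ii), where $c_\infty=2a_\infty b_\infty$ because $m\to1$. Finally, \eqref{A:mu} gives $\mu_i\to2$, which with Step $2$ proves (iii). \qed

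\begin{thebibliography}{99}

\bibitem{An06} M. T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006), 219--261.

\bibitem{An08} M. T. Anderson, \emph{A survey of Einstein metrics on 4-manifolds}, arXiv:0810.4830.

\bibitem{Ba12} R. Bamler, \emph{Construction of Einstein metrics by generalized Dehn filling}, J. Eur. Math. Soc. 14 (2012), 887--909.

\bibitem{Be87} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Bi00} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).

\bibitem{Bi13} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. 192 (2013), 197--252.

\bibitem{BR09} O. Biquard, Y. Rollin, \emph{Wormholes in ACH Einstein manifolds}, Trans. Amer. Math. Soc. 361 (2009), 2021--2046.

\bibitem{CL21} X. X. Chen, Y. Li, \emph{On the geometry of asymptotically flat manifolds}, arXiv:1908.07248.

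\bibitem{CS26} A. C.-P. Chu, D. Stern, \emph{A variational construction for Einstein metrics on connected sums of $S^2\times S^2$}, arXiv:2610.29882.

\bibitem{DS18} L. F. Di Cerbo, M. Stover, \emph{Classification and arithmeticity of toroidal compactifications with $3\bar c_2=\bar c_1^2=3$}, Geom. Topol. 22 (2018), 2465--2510.

\bibitem{Do83} S. K. Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. 18 (1983), 279--315.

\bibitem{FKS21} J. Fine, K. Krasnov, M. Singer, \emph{Local rigidity of Einstein 4-manifolds satisfying a chiral curvature condition}, Math. Ann. 379 (2021), 569--588.

\bibitem{FP20} J. Fine, B. Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. 33 (2020), 991--1038.

\bibitem{Fr82} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982), 357--453.

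\bibitem{FHJ25} X. Fu, H.-J. Hein, X. Jiang, \emph{A continuous cusp closing process for negative K\"ahler-Einstein metrics}, Geom. Funct. Anal. 35 (2025).

\bibitem{GH78} G. W. Gibbons, S. W. Hawking, \emph{Gravitational multi-instantons}, Phys. Lett. B 78 (1978), 430--432.

\bibitem{GW00} M. Gross, P. M. H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. 55 (2000), 475--546.

\bibitem{GL99} M. J. Gursky, C. LeBrun, \emph{On Einstein manifolds of positive sectional curvature}, Ann. Global Anal. Geom. 17 (1999), 315--328.

\bibitem{Hir84} F. Hirzebruch, \emph{Chern numbers of algebraic surfaces: an example}, Math. Ann. 266 (1984), 351--356.

\bibitem{Hit74} N. Hitchin, \emph{Compact four-dimensional Einstein manifolds}, J. Differential Geom. 9 (1974), 435--441.

\bibitem{Ho86} R.-P. Holzapfel, \emph{Chern numbers of algebraic surfaces: Hirzebruch's examples are Picard modular surfaces}, Math. Nachr. 126 (1986), 255--273.

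\bibitem{Le26} C. LeBrun, \emph{An overview of Einstein 4-manifolds}, arXiv:2609.03033.

\bibitem{LS24} M. Li, S. Sun, \emph{On conical asymptotically flat manifolds}, arXiv:2410.11168.

\bibitem{LZ26} M. Li, R. Zhang, \emph{On the structure and asymptotic geometry of gravitational instantons, I}, arXiv:2612.10407.

\bibitem{OV96} H. Ooguri, C. Vafa, \emph{Summing up Dirichlet instantons}, Phys. Rev. Lett. 77 (1996), 3296--3298.

\bibitem{Oz26} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem{Th69} J. A. Thorpe, \emph{Some remarks on the Gauss-Bonnet integral}, J. Math. Mech. 18 (1969), 779--786.

\end{thebibliography}
\end{document}
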